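\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newcommand{\HH}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\PP}{\mathcal P}
\newcommand{\Al}{\mathcal A}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem{que}{Question}
\numberwithin{equation}{section}

\title{Geodesic knots in hyperbolic and negatively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which complete hyperbolic manifolds contain infinitely many simple closed geodesics, or ``geodesic knots''. Earlier general results assumed finite volume or a cusp of maximal rank. In every dimension, and with no finiteness assumption, we show that the only non-elementary exceptions are the Fuchsian manifolds built on a thrice-punctured sphere or a twice-punctured projective plane. In a non-elementary manifold which is not Fuchsian, geodesic knots grow at the rate given by the critical exponent. If it is also geometrically finite, then all but an exponentially small proportion of its closed geodesics are simple. We prove this last conclusion for every closed manifold of variable negative curvature and dimension at least three as well.
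\end{abstract}

\maketitle

\section{Introduction}

A closed geodesic is \emph{simple} if its image is an embedded circle. Sakai~\cite{Sak} called such a curve in a hyperbolic 3--manifold a geodesic knot, and we keep the name in all dimensions. Our manifolds are connected and complete, but need not be orientable. Closed geodesics are primitive and unoriented.

The existence of one geodesic knot is well understood. Adams, Hass and Scott~\cite{AHS} showed that a non-elementary orientable hyperbolic 3--manifold has one unless its group is the Fuchsian group of the thrice-punctured sphere. Kuhlmann~\cite{K1} raised the next question.

\begin{que}\label{que}
For which hyperbolic 3--manifolds is the set of geodesic knots infinite?
\end{que}

Chinburg and Reid~\cite{CR} gave closed examples in which every closed geodesic is simple. Kuhlmann proved that the set is infinite for all cusped orientable 3--manifolds of finite volume~\cite{K1}, and for certain closed ones~\cite{K2}. Xia~\cite{Xia} treated non-elementary 3--manifolds with a cusp of rank two, and $n$--manifolds with a toral cusp. The case of finite volume was recently settled in all dimensions $n\ge3$. Luo and Markovi\'c~\cite{LM} showed that most closed geodesics in a closed hyperbolic $n$--manifold are simple, and have embedded collars of polynomial width. Independently, Han and Yang~\cite{HY} showed that in finite volume there are $O(e^{(n-1-\eta)L})$ nonsimple closed geodesics of length at most $L$, for a small $\eta>0$ depending on $n$. In variable curvature, Rademacher~\cite{Rad} showed that all closed geodesics are simple for a generic metric on a closed manifold of dimension at least three.

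In this paper we answer Question~\ref{que} completely. Let $M=\HH^n/\Gamma$ and let $\Lambda$ be the limit set of $\Gamma$. We call $M$ \emph{elementary} if $\Lambda$ is finite, and \emph{Fuchsian} if $\Lambda$ is an infinite subset of a round circle. In the Fuchsian case $\Gamma$ preserves a plane, whose quotient is an embedded totally geodesic surface $\Sigma\subset M$.

\begin{thm}\label{thmclass}
A hyperbolic $n$--manifold, $n\ge2$, contains infinitely many geodesic knots unless it is elementary, or is Fuchsian with $\Sigma$ homeomorphic to a thrice-punctured sphere or a twice-punctured projective plane. In these cases it contains at most four.
\end{thm}

Here $\Gamma$ need not be finitely generated. We also count the knots. Fix a point $o$ in the universal cover, put $|g|=\dist(o,go)$, and let
\[
\delta=\limsup_{R\to\infty}\frac1R\log\#\{g\in\Gamma:|g|\le R\}
\]
be the critical exponent. At most $e^{(\delta+o(1))L}$ closed geodesics of length at most $L$ meet a given compact set, so the following rate is the largest possible.

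\begin{thm}\label{thmgrowth}
Let $M$ be a hyperbolic manifold which is neither elementary nor Fuchsian. There is a compact subset of $M$ which is met by $e^{(\delta+o(1))L}$ geodesic knots of length at most $L$, as $L\to\infty$.
\end{thm}

Under a finiteness assumption almost all closed geodesics are simple, and this does not depend on the curvature being constant.

\begin{thm}\label{thmgeneric}
Let $M$ be either
\begin{itemize}
\item[(a)] a geometrically finite hyperbolic manifold which is neither elementary nor Fuchsian, or
\item[(b)] a closed manifold of dimension at least three with a smooth metric of negative sectional curvature.
\end{itemize}
Then for some $\eta>0$ there are $O(e^{(\delta-\eta)L})$ nonsimple closed geodesics of length at most $L$. Hence the number of geodesic knots of length at most $L$ is asymptotic to $e^{\delta L}/(2\delta L)$.

If $M$ is a hyperbolic $n$--manifold of finite volume, $n\ge3$, then any $\eta<(n-2)/8$ will do, and $\eta=(n-2)/4$ will do if $M$ is closed.
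\end{thm}

The asymptotic formula follows from the first assertion and the prime geodesic theorem, which gives this formula for the number of all closed geodesics; see Roblin~\cite{Rob} for (a) and Margulis~\cite{Mar} for (b).

The idea is as follows. A self-intersection cuts a closed geodesic into two loops. The shorter loop gives a deck transformation $a$, and a lift of the geodesic meets its image under $a$. In constant curvature this puts four points at infinity on a circle, which is a polynomial condition on the endpoints of the lift. These endpoints are steered by the longer loop, and each successive stretch of that loop has a definite chance of violating the condition. In variable curvature the condition confines one endpoint to a smooth curve, which the geodesic flow may fold badly. We show that the curve nevertheless misses a set of definite size at a definite proportion of all scales.

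The coplanarity obstruction goes back to~\cite{CR}. Han and Yang~\cite{HY} already use the two loops, a polynomial of bounded degree, and a separate count of long cusp excursions. Their way of escaping from the polynomial uses lattice point counting, and ours is different. Throughout, $C$ denotes a positive constant which may change from line to line.

\section{A polynomial that detects crossings}\label{secpoly}

Let $M=\HH^n/\Gamma$ be neither elementary nor Fuchsian. The smallest totally geodesic subspace whose boundary contains $\Lambda$ is $\Gamma$--invariant and contains every axis. The group acts freely on it, and the quotient embeds in $M$. So for such $M$ we may always assume that $n\ge3$ and that $\Lambda$ lies in no proper round subsphere of the sphere at infinity $\Sph$.

Take $o$ to be the centre of the ball model, so that $\Sph$ is the unit sphere in $\R^n$, and put $\hat\xi=(\xi,1)\in\R^{n,1}$ for $\xi\in\Sph$. An isometry $g$ acts linearly on $\R^{n,1}$, and $g\hat\xi$ is $\widehat{g\xi}$ multiplied by a number between $e^{-|g|}$ and $e^{|g|}$. Let $\PP$ be the space of functions on $\Sph$ given by homogeneous quartic polynomials in $\hat\xi$, with the supremum norm. Substituting $g\hat\xi$ for $\hat\xi$ defines a linear automorphism $g^*$ of $\PP$, with
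\begin{equation}\label{eqaction}
e^{-4|g|}\,|Q(g\xi)|\le|g^*Q(\xi)|\le e^{4|g|}\,|Q(g\xi)|.
\end{equation}
In the same way pairs of isometries act on the space $\PP\otimes\PP$ of functions on $\Sph\times\Sph$. Both spaces have finite dimension, so their elements of norm one are uniformly Lipschitz.

For $a\in\Gamma$, let $P_a(\xi,\zeta)$ be the Euclidean Gram determinant of $\hat\xi,\hat\zeta,a\hat\xi,a\hat\zeta$. It belongs to $\PP\otimes\PP$, and vanishes exactly when these four vectors are linearly dependent.

\begin{lem}\label{lempoly}
If the line with endpoints $\xi,\zeta$ meets its image under $a$, then $P_a(\xi,\zeta)=0$. If $a\ne1$, then $P_a$ is not identically zero.
\end{lem}

\begin{proof}
Lines which meet correspond to two-dimensional subspaces of $\R^{n,1}$ with a common nonzero vector. This gives the first statement.

Suppose that $P_a\equiv0$, and let $\xi$ be any point with $a\xi\ne\xi$. For every third point $\zeta$, the point $a\zeta$ lies on the circle through $\xi,a\xi,\zeta$. So $a$ preserves each circle through $\xi$ and $a\xi$. As $n\ge3$ there are two such circles, and they meet only in $\{\xi,a\xi\}$. Hence $a^2\xi=\xi$. Thus $a^2=1$, and $a=1$ because $\Gamma$ is torsion-free.
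\end{proof}

The next lemma is the familiar Zariski density of the limit set.

\begin{lem}\label{lemdense}
There is a finite set $Y\subset\Lambda$ on which no nonzero $Q\in\PP$ vanishes identically. It can be chosen disjoint from any given finite set.
\end{lem}

\begin{proof}
Let $W\subset\PP$ consist of the functions vanishing on $\Lambda$. Its stabiliser in $\Isom(\HH^n)$ is algebraic and contains $\Gamma$, so the identity component contains a subgroup of finite index in $\Gamma$. This component therefore fixes no point of $\HH^n\cup\Sph$ and preserves no proper totally geodesic subspace. A connected Lie subgroup with these properties is the whole identity component of $\Isom(\HH^n)$, by~\cite{CG} or~\cite[Theorem 1.1]{BZ}. It is then transitive on $\Sph$, so $W=0$. Thus evaluations at $\dim\PP$ suitable points of $\Lambda$ form a basis of the dual of $\PP$. This is an open condition on the points, and $\Lambda$ has no isolated points.
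\end{proof}

\section{A large family of closed geodesics}\label{secfamily}

We now build a free semigroup in $\Gamma$ whose growth rate is close to $\delta$, in the manner of Bishop and Jones~\cite{BJ}. We include a few extra generators, which will be used to escape from polynomials.

For $g\ne1$ let $g_+\in\Sph$ be the endpoint of the ray from $o$ through $go$, and put $g_-=(g^{-1})_+$. We use the following standard estimate, in which $C$ depends only on $r>0$:
\begin{equation}\label{eqcontract}
\text{on }\{\xi:|\xi-g_-|\ge r\},\quad g\text{ is $Ce^{-|g|}$--Lipschitz and }|g\xi-g_+|\le Ce^{-|g|}.
\end{equation}

By compactness there is a point $(y_0,y_0')\in\Sph\times\Sph$ such that, for each of its neighbourhoods, the elements $g$ with $(g_+,g_-)$ in that neighbourhood have growth exponent $\delta$. Replacing $g$ by $fg$, for a fixed $f\in\Gamma$, replaces this point by $(fy_0,y_0')$. So we may assume $y_0\ne y_0'$. Choose sets $\{y_1,\dots,y_d\}$ and $\{y_1',\dots,y_d'\}$ as in Lemma~\ref{lemdense}, with all $2d+2$ points distinct.

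Let $U_i$ and $U_i'$ be the closed balls of radius $r$ about $y_i$ and $y_i'$. If $P\in\PP\otimes\PP$ has norm one, then $\max_{i,j\ge1}|P(y_i,y_j')|$ is bounded away from zero. So we can fix $r$ small enough that all the balls are disjoint and
\begin{equation}\label{eqescape}
\text{each nonzero $P\in\PP\otimes\PP$ is nowhere zero on some $U_i\times U_j'$ with $i,j\ge1$.}
\end{equation}
Put $U=\bigcup_{i\ge0}U_i$ and $U'=\bigcup_{i\ge0}U_i'$. Fix $D$ such that every line from $U'$ to $U$ passes within $D$ of $o$.

\begin{defn}
An element $g\in\Gamma$ is a \emph{letter of type $i$} if $gU\subset U_i$ and $g^{-1}U'\subset U_i'$, and the maps $g|_U$ and $g^{-1}|_{U'}$ are $\frac12$--Lipschitz.
\end{defn}

By \eqref{eqcontract}, this holds whenever $|g|$ is large and $g_+,g_-$ are within $r/2$ of $y_i,y_i'$. The pairs of fixed points of loxodromic elements are dense in $\Lambda\times\Lambda$, so there is a letter $f_i$ of type $i$ for each $i\ge1$.

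Let $\eps>0$. There are arbitrarily large $R$ for which at least $e^{(\delta-\eps)R}$ elements with $R-1<|g|\le R$ satisfy the above condition for type $0$. For each of them $gU$ lies within $Ce^{-R}$ of $g_+$. If two of the sets $gU$ meet, then the two points $go$ are a bounded distance apart. So for a suitable large $R\ge\max|f_i|$ we can select $e^{(\delta-2\eps)R}$ of these letters, or more, with disjoint sets $gU$. Adding $f_1,\dots,f_d$ gives a finite alphabet $\Al$. The sets $sU$, $s\in\Al$, are disjoint subsets of $U$, so distinct words of the same length give distinct elements of $\Gamma$.

Given a word $w=s_1\cdots s_N$, extend its letters periodically and put $g_i=s_{i+1}\cdots s_{i+N}$. Then $g_i$ contracts $U$ and $g_i^{-1}$ contracts $U'$. So $g_i$ is loxodromic, with fixed points
\begin{equation}\label{eqfixed}
\xi_i^+\in s_{i+1}U,\qquad \xi_i^-\in s_i^{-1}U',
\end{equation}
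and its axis $\ell_i$ passes within $D$ of $o$. Define $w_j$ for $j\in\Z$ by $w_0=1$ and $w_j=w_{j-1}s_j$, so that $\ell_0=w_j\ell_j$. The points $w_jo$ lie within $D$ of $\ell_0$, advance in steps of length at most $R$, and tend to both ends of $\ell_0$. Hence every point of $\ell_0$ is within $R+D$ of one of them. The image of $\ell_0$ in $M$ is a closed geodesic $\gamma_w$ of length at most $NR$.

\section{Most of the family is simple}\label{secsimple}

\begin{lem}\label{lemrandom}
For a uniformly random word $w\in\Al^N$, the probability that $\gamma_w$ is nonsimple is at most $CN^2(1-|\Al|^{-2})^{\lfloor N/4\rfloor}$, where $C$ does not depend on $N$.
\end{lem}

\begin{proof}
Say that two lines \emph{cross} if they meet and are distinct. If $\gamma_w$ is nonsimple, then $b\ell_0$ crosses $\ell_0$ for some $b\in\Gamma$. Take $p\in\ell_0$ with $bp\in\ell_0$, and choose $w_io$ and $w_jo$ within $R+D$ of $p$ and $bp$. Then $c=w_j^{-1}bw_i$ satisfies $|c|\le2(R+D)$, and $c\ell_i$ crosses $\ell_j$. The line $\ell_i$ depends only on $i$ modulo $N$, and we may exchange $(i,j,c)$ with $(j,i,c^{-1})$. So we may assume $0\le i<N$ and $0\le j-i\le N/2$. This leaves at most $CN^2$ triples $(i,j,c)$.

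Fix a triple and condition on $s_{i+1},\dots,s_j$. This determines $a=s_{i+1}\cdots s_jc$. If $c\ell_i$ crosses $\ell_j$, then $a\ell_i$ crosses $\ell_i$, so $a\ne1$ and $P_a(\xi_i^+,\xi_i^-)=0$.

Assume then that $a\ne1$. For $m=1,\dots,\lfloor N/4\rfloor$ in turn, reveal the two letters $s_{j+m}$ and $s_{i+1-m}$. Their positions are distinct modulo $N$ from each other and from all those revealed before. Before step $m$ we know
\[
u=s_{i+1}\cdots s_{j+m-1}\qquad\text{and}\qquad v=(s_{i+2-m}\cdots s_i)^{-1},
\]
and by \eqref{eqfixed} we have $u^{-1}\xi_i^+\in s_{j+m}U$ and $v^{-1}\xi_i^-\in s_{i+1-m}^{-1}U'$. The function $P_a(u\hat\xi,v\hat\zeta)$ is a nonzero element of $\PP\otimes\PP$ by Lemma~\ref{lempoly}. By \eqref{eqescape} it is nowhere zero on some $U_k\times U_l'$ with $k,l\ge1$. With conditional probability $|\Al|^{-2}$ the two new letters are $f_k$ and $f_l$, and then $P_a(\xi_i^+,\xi_i^-)\ne0$ whatever the remaining letters are. The probability that this happens at none of the steps is at most $(1-|\Al|^{-2})^{\lfloor N/4\rfloor}$.
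\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmgrowth}]
Take the compact set to be the image of the closed ball $B(o,D)$, which does not depend on $\eps$. A closed geodesic of length at most $L$ which meets it is represented by an element with $|g|\le L+2D$. This gives the upper bound.

For the lower bound let $N=\lfloor L/R\rfloor$. When $L$ is large, Lemma~\ref{lemrandom} gives at least $\frac12|\Al|^N$ elements of translation length at most $L$ whose axes meet $B(o,D)$ and project to geodesic knots. The covering map has bounded multiplicity on $B(o,D+1)$, so a closed geodesic of length $\lambda$ has at most $C\lambda$ lifts meeting $B(o,D)$. Each lift is the axis of at most $2L/\lambda$ elements of translation length at most $L$. We therefore obtain at least $e^{(\delta-2\eps)(L-R)}/(CL)$ distinct knots, and $\eps$ was arbitrary.
\end{proof}

We can now answer Question~\ref{que}.

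\begin{proof}[Proof of Theorem~\ref{thmclass}]
An elementary manifold has at most one closed geodesic. A non-elementary group has $\delta>0$, so by Theorem~\ref{thmgrowth} only the Fuchsian case remains. There the closed geodesics of $M$ are those of $\Sigma$, and we use classical facts about curves on surfaces; see~\cite{Gen} for the nonorientable case.

A thrice-punctured sphere has at most three simple closed geodesics, all peripheral. A twice-punctured projective plane has two one-sided ones and at most two others, which are peripheral. Any other $\Sigma$ has a handle, or two cross-caps, or one cross-cap and at least three ends, or at least four ends. So it contains a $\pi_1$--injective compact subsurface which is a one-holed torus, a one-holed Klein bottle or a four-holed sphere. Each of these carries infinitely many homotopy classes of essential non-peripheral simple closed curves which do not bound M\"obius bands. (In the Klein bottle, apply the powers of a Dehn twist to a one-sided curve.) These classes remain distinct in $\Sigma$ and are represented by simple closed geodesics.
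\end{proof}

\section{Sets with many holes are rarely hit}\label{secholes}

For Theorem~\ref{thmgeneric} we must count in the whole group. Let $M=X/\Gamma$ be as in (a) or (b). In case (b) we scale the metric so that the curvature lies in $[-b^2,-1]$, and choose a closed ball $K=B(o,r_0)$ with $\Gamma K=X$. In case (a) there is a $\Gamma$--invariant family of disjoint horoballs, centred at the parabolic fixed points, outside which $\Gamma$ acts cocompactly on the convex hull of $\Lambda$~\cite{Bow}. We then choose $K=B(o,r_0)$ so that $\Gamma K$ covers this part of the hull. In both cases every closed geodesic has a lift meeting $K$.

Let $\varrho(\xi,\zeta)=e^{-(\xi|\zeta)_o}$ be the visual metric on $\partial X$~\cite{Bou}; on $\Sph$ it is half the Euclidean distance. Define $u_\pm\in\partial X$ as before, arbitrarily when $u=1$, and put
\[
V(u,A)=\{\xi:\varrho(\xi,u_+)\le Ae^{-|u|}\}.
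\]
For a fixed large $r\ge2r_0$, the \emph{shadow} $\Sh(u)$ is the set of $\xi$ such that the ray $[o,\xi)$ meets $B(uo,r)$. By convexity it contains the endpoint of every ray which starts in $K$ and meets $uK$. Let $\nu$ be a Patterson--Sullivan probability measure at $o$, whose support is $\Lambda$. We use the following standard facts~\cite{Sul,Bou,Rob}.
\begin{itemize}
\item[(i)] $\varrho(g\xi,g\zeta)\ge e^{-|g|}\varrho(\xi,\zeta)$, and $\nu(gE)\ge e^{-\delta|g|}\nu(E)$.
\item[(ii)] $\Sh(u)\subset V(u,C)$, and $\nu(\Sh(u))\ge e^{-\delta|u|}/C$, and $\nu(V(u,A))\le C_Ae^{-\delta|u|}$.
\item[(iii)] A point lies in $V(u,A)$ for at most $C_A$ elements $u$ with $|u|$ in a given unit interval.
\item[(iv)] $\#\{g:|g|\le R\}\le Ce^{\delta R}$. Hence $\sum_{|g|\le R}e^{-\delta|g|}\le CR$ for $R\ge1$.
\end{itemize}

\begin{defn}
Let $E\subset\partial X$ and $c>0$. An element $u$ is a \emph{$c$--hole} of $E$ if the set
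\[
W(u)=\{\xi\in V(u,1/c):\varrho(\xi,E)\ge ce^{-|u|}\}
\]
has measure at least $ce^{-\delta|u|}$. We say that $u$ \emph{passes $m$ $c$--holes} of $E$ if some $\xi\in E\cap\Sh(u)$ lies in $\Sh(u')$ for at least $m$ different $c$--holes $u'$ with $|u'|\le|u|$.
\end{defn}

The next lemma is a version of the principle that sets which are porous at a definite proportion of scales are small; compare Koskela and Rohde~\cite{KR}.

\begin{lem}\label{lemholes}
For each $c>0$ there are $C,\eta_c>0$ with the following property. For all $E\subset\partial X$ and $m,T\ge1$, the sum of $e^{-\delta|u|}$ over the elements $u$ with $|u|\le T$ which pass $m$ $c$--holes of $E$ is at most $CTe^{-\eta_cm}$.
\end{lem}

\begin{proof}
Let $\mathcal H$ be the set of $c$--holes whose shadows meet $E$. If $u\in\mathcal H$ and $\xi\in W(u)$, then $\varrho(\xi,E)$ is comparable to $e^{-|u|}$. So $\xi$ determines $|u|$ up to a bounded error, and by (iii) the sets $W(u)$, $u\in\mathcal H$, have bounded overlap.

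Write $u'\preceq u$ if $|u'|\le|u|$ and the two shadows meet. In that case $W(u)$ and $\Sh(u)$ lie in $V(u',C)$. By (ii) and (iii) there is $C_1\ge1$, depending on $c$ but not on $E$, such that for all $u'\in\Gamma$
\[
\sum_{u\in\mathcal H,\ u'\preceq u}e^{-\delta|u|}\le C_1e^{-\delta|u'|},\qquad
\sum_{|u|\le T,\ u'\preceq u}e^{-\delta|u|}\le C_1Te^{-\delta|u'|}.
\]
Note that $1\preceq u$ for every $u$. So the sum of $e^{-\delta|u|}$ over all chains $u_1\preceq\dots\preceq u_j\preceq u$, with $u_i\in\mathcal H$ and $|u|\le T$, is at most $C_1^{j+1}T$. Take $j=\lfloor m/(eC_1)\rfloor$. An element which passes $m$ holes is the last term of at least $\binom{\lceil m\rceil}{j}\ge(eC_1)^j$ such chains. The sum in the statement is therefore at most $C_1Te^{-j}$.
\end{proof}

It suffices to count nonsimple geodesics with length in $(L-1,L]$, for large $L$. We record each of them by four group elements.

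\begin{lem}\label{lemcut}
Let $0\le\eps\le1/300$ and let $L$ be large. Let $\gamma$ be a nonsimple closed geodesic with length in $(L-1,L]$, and suppose that every arc of length $\eps L$ in a lift of $\gamma$ meets $\Gamma K$. Then there are a lift $\ell$, directed from $\xi^-$ to $\xi^+$, and elements $h,a,v,u\in\Gamma$ with $a\ne1$, such that:
\begin{enumerate}
\item $\ell$ is the axis of $uv^{-1}h^{-1}$;
\item $|h|+|v|+|u|\le L+6r_0$, and $|v|\ge L/4$, and $|u|\ge L/9$;
\item $\ell$ meets $K$ and $hK$, and $\xi^+\in\Sh(u)$, and $h^{-1}\xi^-\in\Sh(v)$;
\item there is $p\in\ell$ such that $ap$ lies further along $\ell$, with $p$ within $\eps L$ of $hK$ and $ap$ within $\eps L$ of $K$. In particular $|ah|\le2\eps L+2r_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\lambda$ be the length of $\gamma$. The shorter loop at a self-intersection gives $a\ne1$ with $a\ell(t)=\ell(t+s)$ and $0<s\le\lambda/2$. Put $p=\ell(t)$. We may choose the lift and its parametrisation so that $\ell(0)\in K$ and $t+s\in[-\eps L,0]$. Choose $t_0\in[t-\eps L,t]$ and $t_1\in[L/8,L/8+\eps L]$ with $\ell(t_0)\in hK$ and $\ell(t_1)\in uK$ for some $h,u$. If $g\in\Gamma$ translates $\ell$ by $\lambda$, define $v$ by $hv=g^{-1}u$. Then $\ell(t_1-\lambda)\in hvK$. The numbers $|h|$, $|v|$, $|u|$ are within $2r_0$ of $-t_0$, $\lambda+t_0-t_1$, $t_1$ respectively, and $-t_0\le L/2+2\eps L$. All four statements follow.
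\end{proof}

By (1) and (2), the number of such geodesics is at most
\begin{equation}\label{eqsum}
Ce^{\delta L}\sum_{(h,a,v,u)}e^{-\delta|h|}\,e^{-\delta|v|}\,e^{-\delta|u|},
\end{equation}
where we take one quadruple for each geodesic. By (iv), each of the sums over $h$, $v$ and $u$ is at most $CL$, and there are at most $Ce^{2\delta\eps L}$ choices of $a$ for each $h$. We will show that the sum over $u$ or the sum over $v$ is in fact exponentially small.

\section{Geometrically finite manifolds}\label{secgf}

Let $M$ be as in (a). We first discard the geodesics which spend too long in the cusps, by an estimate of a standard kind; compare~\cite{HY,ST}.

An \emph{excursion} is a segment in the convex hull which meets $\Gamma K$ exactly at its endpoints. It lies in one of the horoballs, and only finitely many horoballs meet $K$. So the elements $g$ for which some excursion joins $K$ to $gK$ lie in finitely many cosets of parabolic subgroups. Let $\Gamma_K$ consist of these elements and those with $|g|\le4r_0$. A parabolic subgroup of rank $j$ has $O(e^{jR/2})$ elements with $|g|\le R$, and $j/2<\delta$~\cite{DOP}. Hence there is $\delta'\in(0,\delta)$ with
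\[
A=\sum_{g\in\Gamma_K}e^{-\delta'|g|}<\infty.
\]

\begin{lem}\label{lemrecurrent}
There are $\theta,\kappa>0$ such that, for each $\eps>0$, all but $Ce^{(\delta-\kappa\eps)L}$ closed geodesics with length in $(L-1,L]$ have the following property. Every arc of a lift, of length $T\in[\eps L,L/2]$, meets at least $\theta T$ of the balls $uK$.
\end{lem}

\begin{proof}
Suppose that an arc fails this condition. Extend it at both ends until it reaches $\Gamma K$, and cut it down to one period if it is then longer than that. We obtain an arc $J$ with endpoints in $\Gamma K$ and length in $(j-1,j]$ for some integer $j\ge\eps L$, which meets at most $\theta j+C$ balls. So $J$ divides into $i\le2\theta j+C$ subarcs, each of which is an excursion or lies in one ball. The element carrying a ball at the start of $J$ to a ball at its end is therefore a product of $i$ elements of $\Gamma_K$, whose norms add up to at most $j+2r_0i$. The number of such products is at most
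\[
\sum_{i\le2\theta j+C}(Ae^{2r_0\delta'})^i\,e^{\delta'j}\le Ce^{(\delta+\delta')j/2},
\]
if $\theta$ is small enough. By (iv) there are at most $Ce^{\delta(L-j)}$ choices for the element describing the rest of the period. Summing over $j$ gives the lemma, with $\kappa=(\delta-\delta')/2$.
\end{proof}

For nonzero $Q\in\PP$ put $E(Q)=\{\xi:|Q(\xi)|\le e^{-L/16}\|Q\|\}$. The next lemma is related to the decay of Patterson--Sullivan measures near hyperplanes proved in~\cite{DFSU}.

\begin{lem}\label{lempolyholes}
There is $c>0$ such that, for large $L$ and all nonzero $Q\in\PP$, every $u$ with $|u|\le L/200$ is a $c$--hole of $E(Q)$.
\end{lem}

\begin{proof}
By \eqref{eqaction}, on $u^{-1}E(Q)$ we have
\[
|u^*Q|\le e^{8|u|-L/16}\|u^*Q\|\le e^{-L/50}\|u^*Q\|.
\]
Fix two disjoint sets as in Lemma~\ref{lemdense}. One of them is a definite distance from $u_-$, and it contains a point $y$ with $|u^*Q(y)|\ge\|u^*Q\|/C$. By the uniform Lipschitz bound, a ball $\Delta$ of fixed radius about $y$ is a definite distance from both $u_-$ and $u^{-1}E(Q)$. By \eqref{eqcontract} and (i), the set $u\Delta$ lies in $V(u,C)$, has distance at least $e^{-|u|}/C$ from $E(Q)$, and has measure at least $e^{-\delta|u|}\nu(\Delta)$. Only finitely many balls $\Delta$ occur, and each is centred in the support of $\nu$.
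\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmgeneric}, case (a)]
Let $0<\eps\le1/300$. By Lemma~\ref{lemrecurrent} we need only count nonsimple geodesics with the property stated there, and Lemma~\ref{lemcut} applies to these. Let $P(\xi,\zeta)$ be $P_a(\hat\xi,h\hat\zeta)$ divided by its norm, and put $\zeta^-=h^{-1}\xi^-$. By Lemma~\ref{lempoly}, $P$ is well defined and $P(\xi^+,\zeta^-)=0$. Choose $\xi_0$, depending only on $(h,a)$, so that $Q_0=P(\xi_0,\cdot)$ has norm one.

Suppose first that $\zeta^-\in E(Q_0)$. Follow $h^{-1}\ell$ backwards from a point of $K$ for time $L/300$. It meets at least $\theta L/300$ balls $u'K$, and each has $\zeta^-\in\Sh(u')$ and $|u'|\le L/200$. By Lemma~\ref{lempolyholes}, $v$ passes $\theta L/300$ $c$--holes of $E(Q_0)$, a set which depends only on $(h,a)$.

Suppose instead that $|Q_0(\zeta^-)|>e^{-L/16}$. Since $\varrho(\zeta^-,v_+)\le Ce^{-L/4}$, the function $Q=P(\cdot,v_+)$ satisfies
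\[
\|Q\|\ge|P(\xi_0,v_+)|\ge\tfrac12e^{-L/16}\qquad\text{and}\qquad|Q(\xi^+)|\le Ce^{-L/4}.
\]
So $\xi^+\in E(Q)$ when $L$ is large. Following $\ell$ forwards from $K$, we see in the same way that $u$ passes $\theta L/300$ $c$--holes of $E(Q)$, a set which depends only on $(h,a,v)$.

Apply Lemma~\ref{lemholes} to the sum over $v$ in the first case, and to the sum over $u$ in the second. It shows that \eqref{eqsum} is at most $CL^3e^{(\delta+2\delta\eps-\eta_0)L}$, where $\eta_0=\eta_c\theta/300$ does not depend on $\eps$. Taking $\eps<\eta_0/(4\delta)$ completes the proof.
\end{proof}

\section{Variable curvature}\label{secvar}

Let $M$ be as in (b), with dimension $n$. Fix $\zeta\in\partial X$; no constant in this section depends on $\zeta$. Let $\beta$ be the Busemann function of $\zeta$ which vanishes at $o$ and increases along the lines leaving $\zeta$. Let $\varphi_t$ be its gradient flow, and let $H_t$ be the horosphere $\{\beta=t\}$.

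We use two standard facts. First, for $t\ge0$ the map $\varphi_t$ multiplies lengths on horospheres by a factor between $e^t$ and $e^{bt}$~\cite{HI}. Second, $\beta$ is smooth and each derivative $\nabla^j\beta$, $j\ge1$, is uniformly bounded. This holds because the graph of $\nabla\beta$ is a weak unstable leaf of the geodesic flow, these leaves are smooth and vary continuously in the $C^\infty$ topology~\cite{HPS}, and $M$ is compact.

Consequently there is a closed ball $B\subset\R^{n-1}$ about $0$, of fixed radius $r_1$, such that at each $x\in X$ the horosphere through $x$ has $2$--bi-Lipschitz normal coordinates $\psi_x$ defined on $3B$. In these charts the coordinate changes, the inclusion into $X$, and the maps $\varphi_t$ for bounded $t$ all have uniformly bounded derivatives of each order. Write $\|\cdot\|_k$ for the $C^k$ norm on $B$.

For $m\ge0$ consider the map $G=\psi_x^{-1}\circ\varphi_{-m}\circ\psi_{\varphi_m(x)}\colon B\to B$. Its first derivative is at most $4e^{-m}$, and its higher derivatives are bounded in terms of $m$. In the chain rule for $D^k(f\circ G)$, the only term involving $D^kf$ is $D^kf(DG,\dots,DG)$. The other terms are controlled by the interpolation inequality $\|f\|_{k-1}\le\eps\|f\|_k+C_\eps\|f\|_0$. So for $k\ge1$ we obtain an inequality of Lasota--Yorke type,
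\begin{equation}\label{eqLY}
\|f\circ G\|_k\le C_ke^{-km}\|f\|_k+C_{k,m}\|f\|_0.
\end{equation}
Iterating it on the coordinate functions, with a step $m$ for which $C_ke^{-km}\le\frac12$, shows that the derivatives of the maps $G$ are in fact bounded independently of $m$.

The following lemma replaces Lemma~\ref{lempolyholes}. Fix an integer $k>3b$.

\begin{lem}\label{lemsmoothholes}
Given $R$, there are $c,\theta>0$ such that the following holds for large $T$. Let $z\in H_0\cap B(o,R)$. Let $F$ be a function on $3B$ with $C^k$ norm at most $e^{T/2}$, one of whose first partial derivatives is identically $1$. Let $E$ be the set of endpoints of the lines from $\zeta$ through
\[
\psi_z\bigl(\{y\in B:|F(y)|\le e^{-T}\}\bigr).
\]
Then every $u$ with $|u|\ge T$ whose shadow meets $E$ passes $\theta T$ $c$--holes of $E$.
\end{lem}

\begin{proof}
Fix $m>2r_0$ with $C_ke^{-km}\le\frac12e^{-3bm}$. Let $\xi\in E\cap\Sh(u)$, and let the line from $\zeta$ to $\xi$ meet $H_{jm}$ at $x_j$. On $B$ define
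\[
f_j=F\circ\psi_z^{-1}\circ\varphi_{-jm}\circ\psi_{x_j},\qquad 0\le j\le J=\lfloor T/(2bm)\rfloor.
\]
Then $\|f_0\|_k\le Ce^{T/2}$, and $f_{j+1}=f_j\circ G$ for a map $G$ as above. The set $\varphi_{-jm}\psi_{x_j}(B)$ contains the ball of radius $r_1e^{-bjm}$ about $x_0$ in $H_0$. As $F$ changes at unit rate in one direction,
\begin{equation}\label{eqlower}
\|f_j\|_0\ge e^{-bjm}/C\ge e^{-T/2}/C.
\end{equation}

Call $j<J$ \emph{good} if $C_{k,m}\|f_j\|_0\ge\frac12e^{-3bm}\|f_j\|_k$. By \eqref{eqLY}, the ratio $\|f_{j+1}\|_k/\|f_j\|_k$ is always at most $A_1=1+C_{k,m}$, and is at most $e^{-3bm}$ when $j$ is not good. If there are $N$ good indices, then
\[
e^{-bmJ}/C\le\|f_J\|_k\le Ce^{T/2}A_1^{N}e^{-3bm(J-N)}.
\]
Since $2bmJ\ge T-2bm$, this gives $(A_1e^{3bm})^N\ge e^{T/2}/C$. So $N\ge\theta T$ for a fixed $\theta>0$ and large $T$.

Let $j$ be good. Then $f_j$ is $C\|f_j\|_0$--Lipschitz, so $|f_j|\ge\frac12\|f_j\|_0$ on a ball of fixed radius inside $B$. By \eqref{eqlower}, $|f_j|>e^{-T}$ on this ball. We have found a ball of fixed radius in $H_{jm}$, within $r_1$ of $x_j$, which no line from $\zeta$ to $E$ meets. Let $\xi'$ be the endpoint of the line from $\zeta$ through its centre. All these lines pass within a bounded distance of $o$, and for such lines the Gromov product of the endpoints is, up to a bounded error, the time at which they separate. Hence
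\[
\varrho(\xi',\xi)\le Ce^{-jm}\qquad\text{and}\qquad\varrho(\xi',E)\ge e^{-jm}/C.
\]
Choose $u_j$ so that $u_jK$ contains the point of $[o,\xi)$ at distance $jm$ from $o$. Since $\Gamma K=X$, fact (ii) shows that every visual ball of radius $t\le1$ has measure at least $t^\delta/C$. Applying this to a ball about $\xi'$, we see that $u_j$ is a $c$--hole of $E$ for a fixed $c>0$. Finally $\xi\in\Sh(u_j)$ and $|u_j|\le T/2+r_0\le|u|$, and the $u_j$ are distinct because $m>2r_0$.
\end{proof}

Next we show that, for given $a$ and $\zeta$, the crossings lie near a bounded number of curves. Let $s_0$ be the length of the shortest closed geodesic in $M$.

\begin{lem}\label{lemcurves}
Let $a\in\Gamma$ and let $\eps>0$ be small. Let $Z$ be the set of $x\in B(o,r_0+1)$ such that $a^{-1}x$ is within $\eps$ of the line from $\zeta$ through $x$, and $\beta(a^{-1}x)\le\beta(x)-s_0/2$. Then the projection of $Z$ to $H_0$ along the flow lies within $C\eps$ of a union of at most $C$ curves $\psi_z\circ\sigma$. Here $z\in H_0\cap B(o,C)$, and $\sigma\colon[0,1]\to\frac12B$ has $C^q$ norm at most $C_q$ for every $q$. The constants do not depend on $a$ or $\eps$.
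\end{lem}

\begin{proof}
Cover $Z$ by a bounded number of balls of a small fixed radius $r_2$, centred in $Z$. Let $x_0$ be one of the centres and put $p_0=a^{-1}x_0$. Let $\pi$ be the projection along the flow onto the horosphere through $p_0$. Near $p_0$ use the coordinates $p(y,\tau)=\varphi_\tau\psi_{p_0}(y)$, and define
\[
\Phi(y,\tau)=\psi_{p_0}^{-1}\,\pi\bigl(a\,p(y,\tau)\bigr).
\]
We have $|\Phi(0,0)|\le C\eps$. Near $x_0$, the map $\pi$ is the projection to the horosphere through $x_0$, followed by $\varphi_{-s}$ with $s=\beta(x_0)-\beta(p_0)\ge s_0/2$. So by the remark after \eqref{eqLY}, $\Phi$ is defined on a fixed neighbourhood of the origin, with uniformly bounded derivatives of each order. Since $a$ is an isometry and $\varphi_{-s}$ contracts horospheres by $e^{-s}$, we have $\|\partial_y\Phi\|\le e^{-s_0/4}$ on a smaller fixed neighbourhood.

If $r_2$ and $\eps$ are small, the contraction principle gives a unique solution $y(\tau)$ of $y=\Phi(y,\tau)$ in this neighbourhood for each $|\tau|\le r_2$. By the implicit function theorem, $y(\tau)$ has uniformly bounded derivatives. Now let $x\in Z\cap B(x_0,r_2)$ and write $a^{-1}x=p(y,\tau)$. The definition of $Z$ gives $|\Phi(y,\tau)-y|\le C\eps$, so $|y-y(\tau)|\le C\eps$. Thus $x$ is within $C\eps$ of the curve $\tau\mapsto a\,p(y(\tau),\tau)$. Its projection to $H_0$ has length at most $Cr_2$ and bounded derivatives, and is the required curve.
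\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmgeneric}, case (b)]
Apply Lemma~\ref{lemcut} with $\eps=0$. Fix $(h,a,v)$ and take $\zeta=hv_+$. We must show that the sum over $u$ in \eqref{eqsum} is exponentially small, uniformly in $(h,a,v)$.

Let $\ell'$ be the line from $\zeta$ to $\xi^+$. We have $\varrho(h^{-1}\xi^-,v_+)\le Ce^{-L/4}$ and $p\in hK$. By comparison with $\HH^2$, the line $\ell'$ passes within $Ce^{-L/4}$ of $p$, and by convexity it passes at least as close to $ap\in K$. Also $\dist(p,ap)\ge s_0$. So the point of $\ell'$ nearest to $ap$ belongs to the set $Z$ of Lemma~\ref{lemcurves}, taken with $\eps=Ce^{-L/4}$. Therefore $\ell'$ meets $H_0$ within $Ce^{-L/4}$ of one of boundedly many curves $\psi_z\circ\sigma$, which depend only on $(h,a,v)$.

Since $n\ge3$, such a curve $\sigma$ has at least two coordinates $\sigma_1,\sigma_2$. We separate off the near-critical points of $\sigma_1$, as in Yomdin~\cite{Yom}. Put $\omega=e^{-L/(50k)}$, and let $q$ be a large integer to be chosen. Cut $[0,1]$ into $\lceil\omega^{-1/q}\rceil$ equal intervals. On each, $\sigma_1'$ is within $C_q'\omega$ of a polynomial of degree less than $q$, where $C_q'\ge1$. Cut again where the absolute value of this polynomial crosses $2C_q'\omega$. We obtain at most $2q\lceil\omega^{-1/q}\rceil$ intervals $I$, each of one of two kinds.
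\begin{itemize}
\item $|\sigma_1'|\le3C_q'\omega$ on $I$. Take $F(y)=y_1-\sigma_1(t)$ for some $t\in I$, and $T=L/(100k)$.
\item $|\sigma_1'|\ge\omega$ on $I$. Then $\chi=\sigma_2\circ(\sigma_1|_I)^{-1}$ has $C^k$ norm at most $C\omega^{-2k}=Ce^{L/25}$. Extend $\chi$ beyond the two ends of its domain by its Taylor polynomials of degree $k$ there. Take $F(y)=y_2-\chi(y_1)$ and $T=L/10$.
\end{itemize}
In both cases, for large $L$, the function $F$ satisfies the hypotheses of Lemma~\ref{lemsmoothholes}, and $|F|\le e^{-T}$ at all points within $Ce^{-L/4}$ of $\sigma(I)$. So $\xi^+$ lies in one of the corresponding sets $E$. Also $\xi^+\in\Sh(u)$ and $|u|\ge L/9\ge T$.

By Lemmas~\ref{lemsmoothholes} and~\ref{lemholes}, each interval $I$ contributes at most $CLe^{-\eta_1L}$ to the sum over $u$, where $\eta_1=\eta_c\theta/(100k)$ does not depend on $q$. Choose $q$ so that $\omega^{-1/q}\le e^{\eta_1L/2}$. Then the sum over $u$ is at most $CLe^{-\eta_1L/2}$, and \eqref{eqsum} is at most $CL^3e^{(\delta-\eta_1/2)L}$.
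\end{proof}

\section{An explicit exponent in finite volume}\label{secexplicit}

It remains to prove the last sentence of Theorem~\ref{thmgeneric}, where $\delta=n-1$. Here a direct count is possible. Like the argument of~\cite{LM}, it moves the crossing point to a net.

\begin{proof}[Proof of the explicit bounds]
Let the \emph{depth} of a point be its distance from $\Gamma K$. In the cusped case put $D=(n-2)L/(8(n-1))$. In the closed case take $\Gamma K=X$ and $D=0$, so that every point has depth zero. A closed geodesic which reaches depth greater than $D$ contains an excursion of length at least $2D$. Parabolic subgroups have rank $n-1$, so the number of these geodesics with length at most $L$ is at most
\begin{equation}\label{eqdeep}
C\sum_{j\ge2D}e^{(n-1)j/2}e^{(n-1)(L-j)}\le Ce^{(n-1)(L-D)}.
\end{equation}

We use three standard facts about depth $j$. The injectivity radius there is at least $e^{-j}/C$. The part of $M$ with depth in $[j,j+1]$ has volume at most $Ce^{-(n-1)j}$. A ball of radius $R\ge1$ contains at most $Ce^{(n-1)(R+j)}$ points of the orbit of a point of depth $j$.

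Let $\gamma$ be nonsimple, of length $\lambda\in(L-1,L]$ and depth at most $D$. Let its shorter loop lift to $[p,ap]\subset\ell$, with length $s\in(k-1,k]$ for an integer $1\le k\le L/2+1$. Note that $s\ge e^{-D}/C$. Put $\eps_k=e^{-(L-k)/2}$ for $k\ge2$, and $\eps_1=e^{-D-L/2}$. Take a maximal $\eps_k$--separated set in the part of $M$ of depth at most $D$, and fix a lift of each of its points. We may choose $\ell$ so that $p$ is within $\eps_k$ of one of these lifts $p'$. For large $L$ there are at most $C\eps_k^{-n}e^{-(n-1)j}$ points $p'$ with depth in $[j,j+1]$, and at most $Ce^{(n-1)(k+j)}$ choices of $a$ for each. So there are at most $C(D+1)\eps_k^{-n}e^{(n-1)k}$ pairs $(p',a)$.

Extend $[p,ap]$ by $(\lambda-s)/2$ at each end, to points $x$ and $z$. Then $gx=z$, where $g$ is the element translating $\ell$ by $\lambda$. Extend $[p',ap']$ by $(L-k)/2$ at each end, to points $x'$ and $z'$. The endpoints of the two original segments are $\eps_k$--close, so
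\[
\dist(x,x'),\ \dist(z,z')\le C+C\eps_ke^{(L-k)/2}/\min(s,1)\le C.
\]
Thus $\dist(gx',z')\le C$, and $x'$ has depth at most $D+C$. This leaves at most $Ce^{(n-1)D}$ choices of $g$ for each pair $(p',a)$. Since $nD\le(n-2)L/4$, the number of geodesics $\gamma$ is at most
\[
C(D+1)e^{(n-1)D}\sum_{k\le L/2+1}\eps_k^{-n}e^{(n-1)k}\le C(D+1)e^{(n-1)D}e^{(3n-2)L/4}.
\]
In the closed case this is $Ce^{(n-1-(n-2)/4)L}$. In the cusped case, both this bound and \eqref{eqdeep} are at most $CLe^{(n-1-(n-2)/8)L}$.
\end{proof}

We close with a remark on sharpness. The list of exceptions in Theorem~\ref{thmclass} and the rate in Theorem~\ref{thmgrowth} are exact, but we do not determine the best $\eta$ in Theorem~\ref{thmgeneric}. The nonsimple geodesics can certainly grow exponentially. If a hyperbolic manifold contains a closed totally geodesic surface, then the nonsimple closed geodesics of that surface already have growth rate $1$. So among closed hyperbolic 3--manifolds, where all closed geodesics together have growth rate $2$, the supremum of the growth rates of the nonsimple ones lies between $1$ and $7/4$.

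\end{document}
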